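# Eisenstein congruences and the number of generators of class groups over totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a totally real field and $p$ an odd prime. Let $\chi$ be a totally odd or totally even mod $p$ Galois character of $F$ which does not factor through $F(\mu_p)$. We prove that the first Galois cohomology group of $\chi$ has dimension at most an absolute constant times the logarithm of the discriminant and the level, whatever the order of $\chi$. The reason is that the number of Hilbert cusp forms congruent to an Eisenstein series is exponential in this dimension. We deduce logarithmic bounds for the number of generators of Iwasawa modules, class groups and $K$-groups as Galois modules.

**Mathematics Subject Classification 2020.** 11F33, 11F80, 11R23, 11R29.

## Introduction

A main purpose of the study of Eisenstein components of Hecke algebras is to find the module structure of class groups, of which the main conjecture gives only the size. Harder and Pink [HP] and Kurihara [Ku] showed that an eigenspace of the cyclotomic Iwasawa module is cyclic when the cuspidal Eisenstein Hecke algebra is Gorenstein. Ohta [O] obtained the converse under a hypothesis on companion forms. These results, like those of Skinner and Wiles [SW1] and of Wake and Wang-Erickson [WWE1], start from an assumption that some class group or some space of forms is as small as possible.

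We ask how many generators such a module can need when nothing is assumed. The only general bound known to us comes from the class number of the field cut out by the character. For a character with values in $\mathbf F_p$ it is proportional to the order of the character. Over a function field, on the other hand, the Grothendieck–Ogg–Shafarevich formula bounds the cohomology of a character by the genus and the degree of the conductor, and the order plays no role. We prove a bound of this kind over totally real fields.

Throughout, $p$ is an odd prime, and $F$ is a totally real field of degree $d$ and discriminant $D_F$. For a finite set $S$ of primes, $G_S$ is the Galois group of the maximal extension of $F$ unramified outside $S$ and infinity. We call a character *cyclotomic* if it factors through $\mathrm{Gal}(F(\mu_p)/F)$.

**Theorem 1.** *Let $\chi:\mathrm{Gal}(\overline F/F)\to\overline{\mathbf F}_p^\times$ be totally odd or totally even, and not cyclotomic. Let $\mathfrak n$ be an ideal divisible by the conductor of $\chi$ and by every prime above $p$, and let $S$ be its set of prime factors. Then*
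$$\dim H^1(G_S,\chi)\le 34\log_2(D_F\,N\mathfrak n).$$

For fixed $\chi$, adding to $S$ the primes up to $x$ which split in $F(\chi,\mu_p)$ gives dimension $\gg\log N\mathfrak n/\log\log N\mathfrak n$. So the order of magnitude is nearly optimal.

For every tame level $N>1$, the theorem shows that the Iwasawa module of [O], 3.4, is generated by at most $34\log_2(Np)$ elements. If the character is $\mathbf F_p$-valued of order about $N$, the class number gives a bound no better than a multiple of $N$. The theorem also applies to fields with nilpotent or, more generally, monomial Galois group; see (4.2.2).

We derive Theorem 1 from a lower bound for the size of Eisenstein components. The spaces in question are defined in 3.1.

**Theorem 2.** *Let $d$ be even, and let $\chi$ be totally odd and not cyclotomic, with $\chi^2\ne1$. Let $M$ be the component attached to $1\oplus\chi$ of the module of Hilbert cusp forms of parallel weight $k\ge2$ and level $\mathfrak n$. Let $S$ be the set of primes dividing $\mathfrak np$. If $M\neq0$, then*
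$$\operatorname{rank}M\ge2^t-1,\qquad t:=\max_\pm\dim H^1(G_S,\chi^{\pm1})-d-2|S|.$$

When the level can be taken prime to $p$, the resulting bound is independent of $p$.

**Theorem 3.** *For each even $k\ge4$ there is a constant $C_k$ with the following property. Let $E/F$ be a finite abelian extension of totally real fields, of conductor $\mathfrak f$, and let $p$ be any odd prime not dividing $D_E$. Then $K_{2k-2}(\mathcal O_E)\otimes\mathbf Z_p$ is generated over $\mathbf Z_p[\mathrm{Gal}(E/F)]$ by at most $C_k\log(2D_FN\mathfrak f)$ elements.*

For residually irreducible representations, exponential lower bounds are a familiar consequence of the complete intersection property proved by Taylor and Wiles [TW]. Eisenstein components need not even be Gorenstein, and Taylor–Wiles primes do not remove the obstructions coming from $\chi^{\pm1}$. Our main observation is that these primes can be chosen to make the obstructions *generic*. The surviving equations then take the form $Xu=u'$, with $X$ a matrix of independent variables. We show that such equations force an exponentially large Hilbert–Samuel multiplicity, while patching bounds this multiplicity by the rank of $M$.

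We use patching in the form due to Diamond [Di] and Kisin [Ki2]. The description of pseudodeformations as torus invariants comes from Bellaïche and Chenevier [BC] and Wang-Erickson [WE]. Ranks of Eisenstein Hecke algebras were related to class groups by Calegari and Emerton [CE], and to cup products in [WWE2]. For modularity lifting in the residually reducible case see Skinner and Wiles [SW2] and Dotto and Thorne [DT]; no such theorem is used here.

Our method does not prove cyclicity. It also says nothing about cyclotomic characters of order greater than two, which are trivial at every Taylor–Wiles prime. In particular, the case $N=1$ of [O] is not covered.

Section 1 contains the commutative algebra. In Section 2 we choose the auxiliary primes and find the equations of the deformation rings. Theorem 2 is proved in Section 3, and Theorems 1 and 3 in Section 4.

## §1. Preliminaries on graded rings

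**1.1. Notation.** Let $\mathcal O$ be a complete discrete valuation ring with prime element $\varpi$ and residue field $\mathfrak k$. We write $\mathfrak m_A$ and $e(A)$ for the maximal ideal and the multiplicity of a local ring $A$.

Give each variable of a power series ring over $\mathcal O$ a weight $0$, $1$ or $-1$. A series is *homogeneous* if all its monomials have the same weight. By a *graded ring* $P$ we mean a quotient of such a ring by an ideal generated by homogeneous series.

Write $P_j$ for the part of weight $j$. Then $P_0$ is a complete Noetherian local ring, and $P_{\pm1}$ is generated over $P_0$ by the variables of weight $\pm1$. The quotient $P_{\pm1}/\mathfrak m_{P_0}P_{\pm1}$ is the weight $\pm1$ part of the cotangent space of $P$. The algebra $\bigoplus P_j$ is of finite type over $P_0$, with completion $P$. We set
$$I(P):=P_1P_{-1}\subset P_0.$$

In the rest of this section, $\mathfrak k$ is algebraically closed.

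**1.2. A multiplicity.** Let $A$ be a complete Noetherian local $\mathcal O$-algebra with residue field $\mathfrak k$, and assume that $A$ is a domain. Let $b$ be a non-zero column vector with entries $b_1,\dots,b_a\in\mathfrak m_A$. Denote by $\Phi\subset\mathbf P^{a-1}_{\mathfrak k}$ the special fibre of the closure of the point $(b_1:\dots:b_a)$ in $\mathbf P^{a-1}_A$.

Let $X$ be an $N\times a$ matrix of variables, and $C$ the image of $A[X]$ in $\mathrm{Frac}(A)[X]/(Xb)$. Let $\widehat C$ be its completion at $(\mathfrak m_A,X)$.

**Lemma (1.2.1).** *The ring $\widehat C$ is a domain of dimension $\dim A+N(a-1)$, and*
$$e(\widehat C)\ge\sum_{i=0}^{\dim\Phi}\binom Ni.$$

*Proof.* The domain $C$ is graded by the degree in $X$, and $\widehat C$ is the product of its graded pieces. Hence $\widehat C$ is a domain. Its dimension is given by the dimension formula.

Let $W$ be the blow-up of $\operatorname{Spec}A$ along the product of $\mathfrak m_A$ and $(b_1,\dots,b_a)$, and let $D$ be the divisor defined by this product. Let $E\subset D$ be the divisor defined by $\mathfrak m_A$. The vector $b$ defines a morphism $\pi:W\to\mathbf P^{a-1}_{\mathcal O}$. Put
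$$h:=c_1(\pi^*\mathcal O(1)),\qquad \zeta:=c_1(\mathcal O_W(-E)),\qquad \mathcal K:=\ker(\mathcal O_W^a\to\pi^*\mathcal O(1)).$$
The total space of $\mathcal K^N$ is proper and birational over $\operatorname{Spec}C$. The inverse image of the closed point is $E$, placed in the zero section, with normal bundle $\mathcal O(E)\oplus\mathcal K^N$. The geometric formula for multiplicities ([Ra]; [F], 4.3) gives
$$e(\widehat C)=\int_E\frac{(1+h)^N}{1-\zeta}=\sum_i\binom Ni\int_Eh^i\zeta^{\dim A-1-i}.$$
Both line bundles are globally generated, so all the integrals are non-negative.

It remains to see that they are positive for $i\le\dim\Phi$. This is the positivity of mixed multiplicities (Trung [Tr]), and we include an argument. Let $Y\subset W$ be integral and closed, with $Y\not\subset D$ and $\dim\pi(Y\cap E)\ge i$. We claim that
$$\int_{Y\cap E}h^i\zeta^{\dim Y-1-i}\ge1.$$
For $i=0$, this number is the multiplicity of the image of $Y$ in $\operatorname{Spec}A$. For $i>0$, choose a hyperplane $H$ over $\mathcal O$ whose inverse image misses a closed point of each component of $Y\cap D$. No component of $Y\cap\pi^{-1}H$ lies in $D$, and one of them satisfies the hypothesis for $i-1$. Our number is the sum, with multiplicities, of the corresponding numbers for these components. The claim follows by induction. ∎

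**1.3. Rings defined by generic matrices.** Let $P'$ be a graded ring, and $P:=P'[[x_1,\dots,x_r]]$ with the $x_j$ of weight $1$. Suppose that we are given column vectors
$$u\in P_1^a,\qquad u'\in (P'_1)^n,\qquad w\in (P'_{-1})^{a'},\qquad w'\in (P'_{-1})^{n'}$$
and an integer $0\le N\le n$, with the following properties:

- $u_j=x_j$ for $j\le r$, and $u_j\in P'$ for $j>r$;
- $u'_i=0$ for $i\le N$;
- the entries of $u,u'$ generate $P_1$, and those of $w,w'$ generate $P_{-1}$.

With matrices $X$ and $Y$ of variables of weight $0$, of sizes $n\times a$ and $n'\times a'$, set
$$\mathcal R:=P[[X,Y]]/(Xu-u',\ Yw-w'),\tag{1.3.1}$$
$$\delta:=\dim P-1+n(a-1)+n'(a'-1).$$

**Proposition (1.3.2).** *Let $\mathfrak p$ be a prime of $\mathcal R_0$ not containing $I(\mathcal R)$. Then $\dim\mathcal R_0/\mathfrak p\le\delta$. If equality holds, then*
$$e(\mathcal R_0/\mathfrak p)\ge2^{\min(r,N)}-1.$$

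*Proof.* The products $u_jw_l$ generate $I(\mathcal R)$. Fix $j,l$ with $u_jw_l\notin\mathfrak p$, and let $A_0$ be the image of $P_0$ in $\mathcal R_0/\mathfrak p$.

After inverting $u_jw_l$, the ring $\bigoplus P_i$ becomes a Laurent polynomial ring in $u_j$ over its part of weight zero. So $\bigoplus P_i$ has a graded quotient which is a domain of transcendence degree one over $A_0$. The dimension formula gives $\dim A_0\le\dim P-1$.

Write $\mathcal R_0/\mathfrak p=A_0[[X,Y]]/\mathfrak P$. We have $\mathfrak P\cap A_0=0$. Since $A_0$ is excellent, the local ring at $\mathfrak P$ is regular. The ideal $\mathfrak P$ contains the $n+n'$ entries of $(Xu-u')w_l$ and $(Yw-w')u_j$. The derivations $\partial/\partial X_{ij}$ and $\partial/\partial Y_{il}$ show that these entries are independent in the cotangent space at $\mathfrak P$. Hence $\mathfrak P$ has height at least $n+n'$, which proves the inequality.

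Now assume equality. Let $X^\circ$ consist of the first $N$ rows of $X$. Define $\mathcal S$ as in (1.3.1), omitting these rows and their equations, so that
$$\mathcal R=\mathcal S[[X^\circ]]/(X^\circ u).$$
Let $\mathfrak q$ be the inverse image of $\mathfrak p$ in $\mathcal S_0$. Put $A:=\mathcal S_0/\mathfrak q$ and $b:=uw_l\in A^a$, and form $\widehat C$ from $A$, $b$ and $X^\circ$.

The kernel of $A[X^\circ]\to C$ is the saturation of $(X^\circ b)$ with respect to $b_j$. Thus $\mathcal R_0/\mathfrak p$ is a quotient of $\widehat C$. The inequality already proved, applied to $\mathcal S$, gives $\dim\mathcal S_0/\mathfrak q'\le\delta-N(a-1)$ for every prime $\mathfrak q'\subset\mathfrak q$. Comparing dimensions, we see that $\mathcal R_0/\mathfrak p=\widehat C$ and that $\mathfrak q$ is a minimal prime.

By (1.2.1), it is now enough to prove that $\dim\Phi\ge r-1$. Let $\Gamma\subset GL_a$ be the group of matrices $\left(\begin{smallmatrix}g&*\\0&1\end{smallmatrix}\right)$ with $g\in GL_r$. An element $\gamma\in\Gamma(\mathcal O)$ acts on $\mathcal S$ by $u\mapsto\gamma u$ and $X\mapsto X\gamma^{-1}$, fixing $P'$ and $Y$. As $\mathfrak q$ is minimal, its stabilizer has finite index. The image of this stabilizer in $\Gamma(\mathfrak k)$ preserves $\Phi$, and it is Zariski dense because $\Gamma$ is connected. So the non-empty set $\Phi$ is $\Gamma$-stable. Every orbit of $\Gamma$ in $\mathbf P^{a-1}$ has dimension at least $r-1$. ∎

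## §2. Deformations of $\chi\oplus1$

**2.1. Galois cohomology.** From now on $\mathcal O$ is the ring of integers of a sufficiently large finite extension of $\mathbf Q_p$. Let $\epsilon$ be the $p$-adic cyclotomic character and $\omega$ its reduction. In Sections 2 and 3, we assume that
$$\chi:G_S\to\mathfrak k^\times\ \text{ is totally odd and not cyclotomic, and }\ \chi^2\ne1.\tag{2.1.1}$$
Here $S$ contains the primes above $p$. We write $G_v$ for a decomposition group, $h^i$ for $\dim H^i$, and $V^*$ for the Tate dual of $V$.

For a finite set $Q$ of primes outside $S$, let $H^i_S(V)$ be the cohomology of the mapping fibre of
$$C^\bullet(G_{S\cup Q},V)\longrightarrow\bigoplus_{v\in S}C^\bullet(G_v,V).$$
Suppose that $V$ is a $G_S$-module with $H^0(G_S,V^*)=0$. Poitou–Tate duality ([NSW], VIII.6) gives $H^3_S(V)=0$ and an exact sequence
$$0\to\ker\Big(H^1(G_S,V^*)\to\bigoplus_{v\in Q}H^1(G_v,V^*)\Big)^\vee\to H^2_S(V)\to\bigoplus_{v\in Q}H^2(G_v,V)\to0.\tag{2.1.2}$$
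The Euler characteristic formulas then give
$$h^2_S(\chi^{\pm1})=h^1_S(\chi^{\pm1}),\qquad h^2_S(\mathfrak k)=h^1_S(\mathfrak k)+d.\tag{2.1.3}$$

We shall only use sets $Q$ whose members satisfy $Nv\equiv1\pmod p$ and $\chi(\mathrm{Frob}_v)\ne1$. At such a prime $\chi^{\pm1}$ has no local cohomology. In particular $H^1(G_{S\cup Q},\chi^{\pm1})=H^1(G_S,\chi^{\pm1})$.

Let $s$ be the number of $v\in S$ with $\chi|_{G_v}=1$. Put $a:=h^1(G_S,\chi)$, and let $r$ be the dimension of the subspace of classes which are trivial at all $v\in S$. Put $n:=h^2_S(\chi)$. Define $a',r',n'$ in the same way from $\chi^{-1}$. By (2.1.3),
$$n=r+s,\qquad n'=r'+s.\tag{2.1.4}$$

**2.2. Choice of the auxiliary primes.** Let $\mathfrak t_Q$ be the space of pairs $(\xi,m)$, where $m\in\mathfrak k^S$ and $\xi:G_{S\cup Q}\to\mathfrak k$ is a homomorphism trivial on $G_v$ for all $v\in S$. This space maps onto $H^1_S(\mathfrak k)$ with one-dimensional kernel. For a cocycle $\beta$ with values in $\chi^{\pm1}$, the pair $(\xi\cup\beta,\ (m_v\beta|_{G_v})_v)$ defines a class in $H^2_S(\chi^{\pm1})$. We obtain a map
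$$\mathfrak t_Q\longrightarrow\bigoplus_\pm\mathrm{Hom}\big(H^1(G_S,\chi^{\pm1}),\,H^2_S(\chi^{\pm1})\big).\tag{2.2.1}$$

**Proposition (2.2.2).** *There is an integer $q$ such that, for every $\nu\ge1$, there is a set $Q$ of $q$ primes outside $S$ with the following properties:*

i) *$Nv\equiv1\pmod{p^\nu}$ and $\chi(\mathrm{Frob}_v)\ne1$ for $v\in Q$;*

ii) *$\dim\mathfrak t_Q=q-d+1$;*

iii) *the map (2.2.1) is surjective.*

*Proof.* Bases of $H^1(G_S,\chi)$ and $H^1(G_S,\chi^{-1})$ define an extension
$$0\to V'\to V\to\mathfrak k\to0,\qquad V':=\chi^{\oplus a}\oplus(\chi^{-1})^{\oplus a'}.$$
Since $\chi\ne\chi^{-1}$, a non-zero map $V\to\chi^{\pm1}$ would give a linear relation in one of these bases. Hence $\mathfrak k$ is the only simple quotient of $V$, and $\mathfrak k(1)$ is the only simple submodule of $V^*$.

We show that every non-zero class $\kappa\in H^1(G_S,V^*)$ is non-zero at some prime satisfying i). Let $L$ be the field cut out by $V$, $\chi$ and $\mu_{p^\nu}$. The group $\Pi:=\mathrm{Gal}(L/F(\chi,\mu_p))$ is an abelian $p$-group. The characters of $\mathrm{Gal}(F(\chi,\mu_p)/F)$ occurring in it are among $1$ and the $\chi^{\pm p^j}$.

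The constituents of $V^*$ are $\omega$ and $\omega\chi^{\pm1}$. None of them occurs in $\Pi$, because $\chi$ is not cyclotomic, and $\omega\chi^{\pm1}$ is even while $\chi$ and $\omega$ are odd. Therefore $H^1(\mathrm{Gal}(L/F),V^*)=0$. So $\kappa(G_L)$ spans a non-zero submodule of $V^*$, and this submodule contains $\mathfrak k(1)$.

Choose $\sigma$ fixing $\mu_{p^\nu}$ with $\chi(\sigma)\ne1$. Then $V^*=\mathfrak k(1)\oplus(\sigma-1)V^*$. Hence $\kappa(\tau)\notin(\sigma-1)V^*$ for some $\tau\in G_L$. One of $\kappa(\sigma)$ and $\kappa(\tau\sigma)$ then lies outside $(\sigma-1)V^*$, and Chebotarev's theorem provides the required prime. The same argument applies with $\mathfrak k(1)$ in place of $V^*$.

Take $q:=h^1(G_S,V^*)+h^1(G_S,\mathfrak k(1))$. We can then choose $Q$ satisfying i) such that the first term of (2.1.2) vanishes both for $V$ and for $\mathfrak k$. For $\mathfrak k$ this gives $h^2_S(\mathfrak k)=q$, and ii) follows from (2.1.3).

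For $V$, it shows that $H^2_S(V')\to H^2_S(V)$ is zero, since $V'$ has no cohomology at the primes of $Q$. Thus the connecting map $H^1_S(\mathfrak k)\to H^2_S(V')$ is onto. Up to the signs of $\xi$ and $m$, this map is (2.2.1). Here we use that $\xi\cup\beta+\beta\cup\xi$ is the coboundary of $-\xi\beta$, a cochain which vanishes on $G_v$ for $v\in S$. ∎

**2.3. Deformation rings.** Fix a lift $\Delta:G_S\to\mathcal O^\times$ of $\chi$ and a complex conjugation $\sigma_0$. Let $R_Q$ represent the lifts $\rho$ of $\mathrm{diag}(\chi,1)$ to $G_{S\cup Q}$ with determinant $\Delta$ and with $\rho(\sigma_0)=\mathrm{diag}(-1,1)$.

This is a graded ring. The diagonal entries of $\rho$ have weight $0$, the entries $\rho_{12}$ have weight $1$, and the entries $\rho_{21}$ have weight $-1$. The diagonal entries of $\rho(g)$ are linear combinations of $\operatorname{tr}\rho(g)$ and $\operatorname{tr}\rho(\sigma_0g)$, and
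$$\rho_{12}(g)\rho_{21}(h)=\rho_{11}(gh)-\rho_{11}(g)\rho_{11}(h).\tag{2.3.1}$$
Hence $(R_Q)_0$ is topologically generated by traces.

We use framings which add only variables of weight zero. For each $v\in S$ with $\chi|_{G_v}\ne1$, fix $g_v\in G_v$ with $\chi(g_v)\ne1$. For $v\in S$, let $R_v$ represent the lifts to $G_v$ with determinant $\Delta$; when $\chi|_{G_v}\ne1$, we require them to be diagonal at $g_v$. Put $R_{\rm loc}:=\widehat\bigotimes_{v\in S}R_v$.

A *frame* of $\rho$ at $v$ is an element $\gamma_v$ of $PGL_2$ with trivial reduction such that:

- $\gamma_v$ is diagonal, if $\chi|_{G_v}=1$;
- $\gamma_v^{-1}\rho(g_v)\gamma_v$ is diagonal, otherwise.

There is a unique frame with diagonal entries $1$, and its other entries have weights $\pm1$. Every frame is obtained from it on multiplying by some $\mathrm{diag}(1+z_v,1)$. Thus the framed lifts are represented by
$$R_Q^\square=R_Q[[z_v:v\in S]],$$
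with the $z_v$ of weight $0$. The representations $\gamma_v^{-1}\rho|_{G_v}\gamma_v$ define a graded map $R_{\rm loc}\to R_Q^\square$.

The tangent spaces of $R_Q^\square$ and $R_v$ in weight $\pm1$ are $H^1(G_S,\chi^{\pm1})$ and $H^1(G_v,\chi^{\pm1})$. The tangent space of $R_Q^\square$ relative to $R_{\rm loc}$ has dimension $r$ in weight $1$ and dimension $r'$ in weight $-1$. In weight $0$ it is $\mathfrak t_Q$. Choose accordingly a graded surjection
$$\mathcal P:=R_{\rm loc}[[x^0,x^+,x^-]]\longrightarrow R_Q^\square$$
which is bijective on relative tangent spaces. Let $\mathfrak a$ be its kernel.

We recall the obstruction map (cf. [Ki2], 3.2) in this setting. Consider a small extension $A'\to A$ of $R_{\rm loc}$-algebras with kernel $J$, and a framed lift over $A$. Lift $\rho$ to a continuous map with determinant $\Delta$. Lift the $\gamma_v$, diagonally where this is required. The failure of $\rho$ to be multiplicative and its failure to induce the given local representations together define a class in $H^2_S(\mathrm{ad}^0)\otimes J$, where $\mathrm{ad}^0=\mathfrak k\oplus\chi\oplus\chi^{-1}$.

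If this class vanishes, we can correct $\rho$ and the $\gamma_v$, and then conjugate so that $\rho(\sigma_0)$ is diagonal. When $\chi|_{G_v}=1$, conjugation by a matrix congruent to $1$ modulo $J$ does not change $\rho|_{G_v}$, so $\gamma_v$ can be left diagonal. Thus the class vanishes exactly when a framed lift to $A'$ exists.

Choosing lifts with homogeneous entries, we obtain linear maps
$$o_\pm:(\mathfrak a/\mathfrak m_{\mathcal P}\mathfrak a)_{\pm1}^\vee\longrightarrow H^2_S(\chi^{\pm1}).\tag{2.3.2}$$
They are injective. Indeed, a non-zero element of the kernel would give a quotient of $\mathcal P$ which is a split small extension of $R_Q^\square$ over $R_{\rm loc}$. Its relative tangent space would be larger than that of $\mathcal P$.

**2.4. The equations.** Set
$$N:=a+s-\sum_{v\in S}h^1(G_v,\chi).$$
Since $\sum_{v\in S}h^1(G_v,\chi)\le d+2|S|$, we have
$$\min(r,N)\ge a-d-2|S|.\tag{2.4.1}$$

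**Proposition (2.4.2).** *There is a ring $\mathcal R$ of the form (1.3.1), with the above values of $r,N,a,n,a',n'$, which has a graded $R_{\rm loc}$-algebra surjection onto $R_Q^\square$ for every $Q$ as in (2.2.2). The ring $P$ is a power series ring over $R_{\rm loc}$ in*
$$q-d+1+r+r'-na-n'a'$$
*variables.*

*Proof.* Take $(\xi,m)\in\mathfrak t_Q$ and $\beta\in H^1(G_S,\chi)$, regarded as tangent vectors. Put $A':=\mathfrak k[\varepsilon,\eta]/(\varepsilon^2,\eta^2)$, with $\varepsilon$ of weight $0$ and $\eta$ of weight $1$. The two vectors define a map $R_Q^\square\to A'/(\varepsilon\eta)$, which sends $R_{\rm loc}$ into $\mathfrak k[\eta]$. Lift it to a graded map $\phi:\mathcal P\to A'$ by using the same formulas on $R_{\rm loc}$ and on the variables. On $\mathfrak a$, the coefficient of $\varepsilon\eta$ in $\phi$ is a functional
$$\phi_{\xi,m,\beta}\in(\mathfrak a/\mathfrak m_{\mathcal P}\mathfrak a)_1^\vee.$$

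We compute its obstruction. Write the upper triangular elements of $PGL_2$ as affine maps. With a suitable normalization of $\xi$,
$$\rho(g):x\mapsto\chi(g)(1+\varepsilon\xi(g))x+\eta\beta(g),\qquad\gamma_v:x\mapsto(1+\varepsilon m_v)x+\eta t_v,$$
for some $t_v\in\mathfrak k$. Over $A'$, the maps $\rho(g)\rho(h)$ and $\rho(gh)$ differ by $\varepsilon\eta\,\xi(g)\chi(g)\beta(h)$. The prescribed local representation is $x\mapsto\chi x+\eta\beta_v$, where $\beta_v:=\beta+(\chi-1)t_v$. It differs from $\gamma_v^{-1}\rho\gamma_v$ by $\varepsilon\eta\,m_v\beta_v$.

Hence $o_+(\phi_{\xi,m,\beta})$ is the class used in (2.2.1), up to the signs of $\xi$ and $m$. The same holds for $\chi^{-1}$, with an overall change of sign. By (2.2.2) iii), the injections $o_\pm$ are therefore bijective. Moreover, the map
$$\mathfrak t_Q\to\bigoplus_\pm\mathrm{Hom}\big(H^1(G_S,\chi^{\pm1}),(\mathfrak a/\mathfrak m_{\mathcal P}\mathfrak a)_{\pm1}^\vee\big),\qquad(\xi,m)\mapsto(\beta\mapsto\phi_{\xi,m,\beta})\tag{2.4.3}$$
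is surjective.

In particular, $\mathfrak a$ has exactly $n$ minimal generators of weight $1$. Their linear parts span the kernel of the cotangent map of $\mathcal P\to R_Q^\square$ in weight $1$. This kernel lies in the cotangent space of $R_{\rm loc}$, and by (2.1.4) its dimension is
$$r+\sum_{v\in S}h^1(G_v,\chi)-a=n-N.$$
Choose $u'_{N+1},\dots,u'_n\in(R_{\rm loc})_1$ giving a basis of it, and put $u'_i:=0$ for $i\le N$. Complete the variables $x^+$ by elements of $(R_{\rm loc})_1$ to a vector $u$ giving a basis of the weight $1$ cotangent space of $R_Q^\square$. These elements of $R_{\rm loc}$ can be chosen independently of $Q$, since the restriction map on $H^1(G_S,\chi)$ does not involve $Q$.

A suitable vector of minimal generators of weight $1$ now has the form $Xu-(1+B)u'$, where the matrices $X$ and $B$ have entries in $\mathfrak m_{\mathcal P_0}$. Multiplying by $(1+B)^{-1}$, we may assume that $B=0$. In the same way, the minimal generators of weight $-1$ can be written as $Yw-w'$.

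The value of $\phi_{\xi,m,\beta}$ on the $i$-th generator is $\sum_j\langle(\xi,m),X_{ij}\rangle\,\beta(u_j)$. So the surjectivity of (2.4.3) says that the entries of $X$ and $Y$ are linearly independent in the relative cotangent space. After a graded automorphism of $\mathcal P$ over $R_{\rm loc}$, they are therefore among the variables $x^0$. By (2.2.2) ii), the number of remaining variables is as stated. ∎

## §3. The size of Eisenstein components

**3.1. Hilbert modular forms.** In this section $d$ is even, and (2.1.1) remains in force. We follow the conventions of Taylor [T2], §1.

Fix $k\ge2$, and let $\psi$ be the Teichmüller lift of $\chi\omega^{1-k}$. Let $\mathfrak n$ be an ideal divisible by the conductor of $\psi$ and by primes of two different residue characteristics. Take for $S$ the set of primes dividing $\mathfrak np$, and put $\Delta:=\psi\epsilon^{k-1}$. Set
$$U(\mathfrak n):=\Big\{g\in GL_2(\widehat{\mathcal O}_F):g\equiv\begin{pmatrix}1&*\\0&1\end{pmatrix}\bmod\mathfrak n\Big\}.$$

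Let $\mathbf D$ be the totally definite quaternion algebra over $F$ split at all finite primes. For open $U\subset U(\mathfrak n)$, let $S_k(U)$ be the module of forms on $\mathbf D^\times\backslash\mathbf D_f^\times$ of level $U$ and central character $\psi\epsilon^{k-2}$, with values in $\bigotimes_{F\to\mathcal O[1/p]}\mathrm{Sym}^{k-2}\mathcal O^2$.

The stabilizers $(U\mathbf A_f^\times\cap g^{-1}\mathbf D^\times g)/F^\times$ are finite, and embed into pro-$l$ groups for two different primes $l$. They are therefore trivial. By Eichler's mass formula, the number of double cosets for $U(\mathfrak n)\mathbf A_f^\times$ is at most $2^{1-d}|\zeta_F(-1)|N\mathfrak n^2$. The functional equation gives $|\zeta_F(-1)|\le12^{-d}D_F^{3/2}$. Hence
$$\operatorname{rank}S_k(U(\mathfrak n))+1\le(k-1)^dD_F^{3/2}N\mathfrak n^2.\tag{3.1.1}$$

Let $\mathfrak m$ be the ideal generated by $\varpi$ and the operators $T_v-1-\psi(v)Nv^{k-1}$ for $v\notin S$. The *Eisenstein component* of Theorem 2 is
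$$M:=S_k(U(\mathfrak n))_{\mathfrak m}.$$
One-dimensional automorphic representations do not contribute to it, because $\chi\ne\omega^{\pm1}$. By Jacquet–Langlands, each eigenform $f$ in $M\otimes\overline{\mathbf Q}_p$ comes from a Hilbert cusp form.

The representation $\rho_f$ is irreducible, has determinant $\Delta$, and is compatible with the local Langlands correspondence at every prime. Above $p$ it is potentially semistable, with Hodge–Tate weights $0$ and $k-1$ ([T1], [Sk]).

Diagonalize $\rho_f(\sigma_0)$ on a stable lattice. The reduction is then triangular. After conjugation by a diagonal matrix over a ramified extension, it becomes $\mathrm{diag}(\chi,1)$. Thus $f$ gives a point of $R_\emptyset$. In the same way, eigenforms with additional level at $Q$ give points of $R_Q$.

**3.2. Existence of congruences.**

**Lemma (3.2.1).** *If $k=2$ and every prime above $p$ divides $\mathfrak n$, then $M\ne0$.*

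*Proof.* Let $\mathcal E$ be the Eisenstein series of weight $2$ and character $\psi$ with normalized coefficients $\sum_{\mathfrak b\mid\mathfrak a}\psi(\mathfrak b)N\mathfrak b$. The form $\mathcal E'(z):=\mathcal E(z)-\mathcal E(pz)$ has level $\mathfrak np$. Its expansions at infinity are integral, with zero constant terms and first coefficient $1$.

Put $l:=\#\mathfrak k$. The power $(\mathcal E')^{l^j}$ has character $\psi$ and weight $\equiv2\pmod{p-1}$, and it is congruent to $\mathcal E'(l^jz)$. In every sufficiently large weight divisible by $p-1$, there is a form of level one and trivial character congruent to $1$ (Hida; see [Si], Theorem 3).

Given $J$, we thus obtain $J$ integral forms of level $\mathfrak np$, character $\psi$ and a common weight $w\equiv2\pmod{p-1}$, whose reductions are linearly independent and killed by $\mathfrak m$. Take $J$ larger than the number of cusps. Then the localization at $\mathfrak m$ contains a non-zero cusp form. By Jacquet–Langlands, $S_w(U(\mathfrak np))_{\mathfrak m}\ne0$.

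Modulo $\varpi$, the module $S_w(U(\mathfrak np))$ is a space of forms of level $U(\mathfrak n)$ with values in an induced representation. The group $U(\mathfrak n)$ acts on this representation through its component at $p$, which is pro-$p$. All constituents are therefore trivial on $U(\mathfrak n)$, and they have the central character of weight $2$. Hence $(S_2(U(\mathfrak n))/\varpi)_{\mathfrak m}\ne0$. ∎

**3.3. Local conditions and auxiliary level.** For $v\mid p$, only finitely many inertial types are compatible with the level $U(\mathfrak n)_v$. Let $\mathcal X_v$ be the set of $\overline{\mathbf Q}_p$-points of $R_v$ which are potentially semistable of one of these types, with weights $0$ and $k-1$. For the other $v\in S$, let $\mathcal X_v$ be the set of all $\overline{\mathbf Q}_p$-points. Let $Z$ be the quotient of $R_{\rm loc}$ by the ideal of $\prod\mathcal X_v$.

This set is stable under conjugation by $\mathrm{diag}(t,1)$ for all units $t$. If $f=\sum f_j$ vanishes on it, then for each of its points $x$ the Laurent series $\sum t^jf_j(x)$ vanishes identically. So $Z$ is graded.

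Inside the full lifting ring with fixed determinant, the corresponding loci have relative dimension $3+[F_v:\mathbf Q_p]$ for $v\mid p$ ([Ki1], Theorem 3.3.4), and $3$ otherwise ([BLGGT], Lemma 1.3.2). When $\chi|_{G_v}\ne1$, the full lifting ring is a power series ring over $R_v$ in two conjugation variables. Consequently
$$\dim Z\le1+d+3|S|-2(|S|-s)=1+d+|S|+2s.\tag{3.3.1}$$

Let $Q$ be as in (2.2.2). Let $\Theta_Q$ be the maximal $p$-quotient of $\prod_{v\in Q}(\mathcal O_F/v)^\times$. Let $U_1(Q)\subset U_0(Q)\subset U(\mathfrak n)$ be the usual Taylor–Wiles subgroups, with quotient $U_0(Q)/U_1(Q)=\Theta_Q$. Let $M_Q$ be the summand of $S_k(U_1(Q))_{\mathfrak m}$ on which $U_v-1$ is topologically nilpotent for all $v\in Q$.

Since $(R_Q)_0$ is generated by traces, the points attached to the eigenforms map it onto the algebra generated by the $T_v$, $v\notin S\cup Q$. So $M_Q$ is an $(R_Q)_0$-module.

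**Lemma (3.3.2).** *The module $M_Q$ is free over $\mathcal O[\Theta_Q]$. Its coinvariants become isomorphic to $M$, as Hecke modules, after inverting $p$. The elements of $\Theta_Q$ act through $(R_Q)_0$.*

*Proof.* The arguments of [T2], §§1–2, apply, as we now indicate. Freeness follows from the triviality of the stabilizers. At $v\in Q$ the residual Frobenius eigenvalues are distinct and $Nv\equiv1$, so no twist of the Steinberg representation occurs.

At level $U_0(Q)$, all the representations are therefore unramified at $v$. Exactly one of their two $U_v$-eigenvalues is congruent to $1$. This gives the second assertion.

The universal representation of $G_v$ is a sum of two characters with values in $(R_Q)_0$. By local-global compatibility, one of them gives the diamond operators at $v$. ∎

**3.4. Proof of Theorem 2.** Put $\mu:=\operatorname{rank}M>0$. Replace the ring $\mathcal R$ of (2.4.2) by $\mathcal R\otimes_{R_{\rm loc}}Z$, which again has the form (1.3.1). By (2.4.2), (2.1.4) and (3.3.1), its invariant $\delta$ satisfies
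$$\delta=\dim Z+q-d+r+r'-n-n'\le1+q+|S|.\tag{3.4.1}$$

Set $\Lambda:=\mathcal O[[y_1,\dots,y_q,(z_v)_{v\in S}]]$. For each $\nu$, choose $Q=Q_\nu$ as in (2.2.2), and let the $1+y_i$ act through generators of the cyclic factors of $\Theta_Q$. Then $M_Q[[z]]$ is free of rank $\mu$ over a quotient $\Lambda/\mathfrak b_\nu$, and the ideals $\mathfrak b_\nu$ tend to zero.

For any choice of frames, the eigenforms give points of $\prod\mathcal X_v$. So the action of $(R_Q^\square)_0$ defines a homomorphism
$$\theta_\nu:\mathcal R_0\to\mathrm{Mat}_\mu(\Lambda/\mathfrak b_\nu).$$
By (3.3.2), there is a local homomorphism $\iota_\nu:\Lambda\to\mathcal R_0$ such that $\theta_\nu\iota_\nu$ is the scalar action.

All the $\rho_f$ are irreducible. Hence the elements (2.3.1) generate an ideal of finite index in the Hecke algebra of $M$, and this ideal contains some $\varpi^c$. By (3.3.2), there are elements $j_\nu\in I(\mathcal R)$ with $\theta_\nu(j_\nu)\equiv\varpi^c\pmod{(y,z)}$, where $c$ does not depend on $\nu$.

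The rings $\mathcal R_0$ and $\Lambda$ are compact. Modulo $\mathfrak m_\Lambda^i$, and for large $\nu$, the map $\theta_\nu$ factors through the finite ring $\mathcal R_0/\mathfrak m_{\mathcal R_0}^{\mu i}$. A subsequence of $(\theta_\nu,\iota_\nu,j_\nu)$ therefore converges. In the limit we obtain an $\mathcal R_0$-module $M_\infty$ which is free of rank $\mu$ over $\Lambda$ through a map $\Lambda\to\mathcal R_0$. We also obtain an element of $I(\mathcal R)$ which is not nilpotent on $M_\infty$. Extend scalars to the completed maximal unramified extension of $\mathcal O$, so that Section 1 applies.

Choose a minimal prime $\mathfrak p$ of the support of $M_\infty$ not containing $I(\mathcal R)$, and put $B:=\mathcal R_0/\mathfrak p$. As $\mathfrak p$ is an associated prime, $B$ embeds into $M_\infty$. Thus $B$ is finite and torsion-free over $\Lambda$, of rank at most $\mu$. It follows that
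$$\dim B=1+q+|S|,\qquad e(B)\le e(\mathfrak m_\Lambda B,B)\le\mu.$$
By (3.4.1), we are in the case of equality of (1.3.2). With (2.4.1), this gives
$$\mu\ge2^{\min(r,N)}-1\ge2^{a-d-2|S|}-1.$$
Reversing the grading gives the same inequality with $a'$ in place of $a$. ∎

## §4. Applications

**4.1. Proof of Theorem 1.** Put $L:=\log_2(D_FN\mathfrak n)$. We have $|S|\le L$. Minkowski's bound $D_F\ge4^{d-1}$ and the inequality $N\mathfrak n\ge3$ give $d\le2L/3$.

*Characters with $\chi^2=1$.* In this case we allow $\chi$ to be cyclotomic. Let $K$ be the field cut out by $\chi$. Class field theory gives
$$h^1(G_S,\chi)\le\log_2h_K+2d+2|S|.$$
Every ideal class contains an ideal of norm at most $D_K^{1/2}$, so $h_K\le D_K\zeta_K(2)\le4^dD_F^2N\mathfrak n$. Hence $h^1(G_S,\chi)\le7L$.

*Other odd characters, $d$ even.* Apply (3.2.1), Theorem 2 and (3.1.1) with weight $2$ and level $2\mathfrak n$. Enlarging $S$ can only increase $h^1$, so
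$$h^1(G_S,\chi)\le d+\tfrac32\log_2D_F+4\log_2N(2\mathfrak n)\le5d+4L\le\tfrac{22}3L.$$

*Other odd characters, $d$ odd.* The group $\mathrm{Gal}(F(\chi,\mu_p)/F)$ is generated by two elements, while $F(\sqrt2,\sqrt3,\sqrt5)$ has degree $8$ over $F$. So for some $l\in\{2,3,5\}$, the field $F':=F(\sqrt l)$ is linearly disjoint from $F(\chi,\mu_p)$ over $F$. Then (2.1.1) holds over $F'$, and restriction to $F'$ is injective on $H^1$. Since $D_{F'}\le12^dD_F^2$, the value of $L$ for $F'$ is at most $4.4L$. Hence $h^1(G_S,\chi)\le33L$.

*Even characters.* The Euler characteristic formula and Poitou–Tate duality give
$$h^1(G_S,\chi)=h^2(G_S,\chi)\le h^1(G_S,\chi^{-1}\omega)+|S|.\tag{4.1.1}$$
The character $\chi^{-1}\omega$ is totally odd and not cyclotomic. So the right side is at most $34L$. ∎

**4.2. Iwasawa modules and class groups.** Let $E/F$ be an abelian extension, finite or infinite, unramified outside $S$ and infinity, with group $G$. Let $X_E$ be the Galois group of the maximal unramified abelian pro-$p$ extension of $E$. For a character $\chi\neq1$ of $G$, all the groups $H^i(G,\chi)$ vanish. The inflation-restriction sequence therefore gives
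$$\mathrm{Hom}_G(X_E,\chi)\hookrightarrow H^1(G_S,\chi).$$
Theorem 1 and Nakayama's lemma yield the following.

**Corollary (4.2.1).** *Let $\chi$ be a character of $G$ satisfying the hypotheses of Theorem 1. Then the localization of $X_E$ at the maximal ideal of $\mathbf Z_p[[G]]$ defined by $\chi$ is generated by at most $34\log_2(D_FN\mathfrak n)$ elements.*

In [O], 3.4, we have $F=\mathbf Q$, and the character has order prime to $p$ and conductor $N$ or $Np$. If $N>1$ it is not cyclotomic, and we obtain the bound stated in the introduction.

A finite group is *monomial* if each of its irreducible representations is induced from a character of a subgroup. Nilpotent and supersolvable groups are monomial.

**Corollary (4.2.2).** *Let $E/\mathbf Q$ be a finite Galois extension, totally real or CM, with monomial group $G$ and root discriminant $\mathrm{rd}_E$. If $p\nmid2|G|D_E$, then $\mathrm{Cl}(E)\otimes\mathbf Z_p$ is generated over $\mathbf Z_p[G]$ by at most $68\log_2(p\cdot\mathrm{rd}_E)$ elements.*

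*Proof.* Let $V=\mathrm{Ind}_H^G\chi$ be irreducible over $\overline{\mathbf F}_p$. Then $H$ contains the centre of $G$. Hence $F:=E^H$ is totally real of degree $d=\dim V$, and $\chi$ is totally odd or totally even. As $p$ is unramified in $E$, the character $\chi$ is either trivial or not cyclotomic.

Let $\mathfrak f$ be the conductor of $\chi$. At each prime, at least half of the powers of $\chi$ have the same conductor exponent as $\chi$. So the conductor-discriminant formula gives $D_FN\mathfrak f\le\mathrm{rd}_E^{2d}$.

Apply Frobenius reciprocity and 4.1 with $\mathfrak n=p\mathfrak f$. The multiplicity of $V$ in $\mathrm{Cl}(E)\otimes\overline{\mathbf F}_p$ is then at most $34\,d\log_2(p\cdot\mathrm{rd}_E^2)$. Its multiplicity in the regular representation is $d$, and the assertion follows. ∎

**4.3. Proof of Theorem 3.** Put $G:=\mathrm{Gal}(E/F)$ and $L:=\log(2D_FN\mathfrak f)$. Let $S$ be the set of primes dividing $p\mathfrak f$. Implied constants depend only on $k$. We have $d\ll L$ and $|S|\ll L$.

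By the theorem of Rost and Voevodsky ([We], VI.8), the group $K_{2k-2}(\mathcal O_E)\otimes\mathbf Z_p$ is the kernel of the surjection
$$H^2(G_{E,S},\mathbf Z_p(k))\longrightarrow\bigoplus_{v\mid\mathfrak f}\bigoplus_{v'\mid v}H^2(E_{v'},\mathbf Z_p(k)).$$
Each inner sum is a cyclic $\mathbf Z_p[G]$-module. Locally it has at most three relations, since the $p$-part of the decomposition group at $v$ is generated by two elements. As $H^2(G_S,-)$ is right exact, it suffices to prove that
$$h^2(G_S,\theta)\ll L,\qquad\theta:=\overline\psi\omega^k,$$
for every character $\overline\psi:G\to\overline{\mathbf F}_p^\times$.

If $\overline\psi=1$, this dimension is at most $|S|$ plus the $p$-rank of $K_{2k-2}(\mathcal O_F)$. The odd part of this group has order dividing $w_k(F)\zeta_F(1-k)$ ([Wi]; [We], VI.8). The logarithm of that number is $\ll L$.

Let $\overline\psi\ne1$. Then $\theta$ is not cyclotomic, because $p$ is unramified in $E$. If $p\le2k$, Theorem 1 gives the bound. Assume $p>2k$. Then $\chi:=\overline\psi\omega^{k-1}$ satisfies (2.1.1), and as in 4.1 we may assume that $d$ is even.

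Removing from $S$ the primes at which $\theta$ is unramified changes $h^1(G_S,\theta)=h^2(G_S,\theta)$ by at most $|S|$. So we may assume that $H^1(\theta)$ is non-zero for the smaller set. Then the $\theta$-part of the $p$-ramified Iwasawa module is non-zero. It has no non-zero finite submodule ([NSW], XI.3), so its characteristic ideal is not the unit ideal. By the main conjecture, including the equality of $\mu$-invariants ([Wi], Theorems 1.3 and 1.4),
$$L(1-w,\psi)\equiv0\pmod\varpi\qquad\text{for all }w\ge2\text{ with }w\equiv k\pmod{p-1}.$$
Here $\psi$ is the Teichmüller lift of $\overline\psi$.

Consider the Eisenstein series of weight $w$ attached to $(1,\psi)$. Its level is the conductor of $\psi$, which is prime to $p$. Its constant terms at all cusps are integral multiples of $L(1-w,\psi)$ ([DK]). For large $w$, every integral system of constant terms with character $\psi$ comes from an integral form ([Si], Theorem 1). The series is therefore congruent to a cusp form. By the Deligne–Serre lemma, there is a cuspidal eigenform with the same residual eigenvalues. These equal $1$ at the primes above $p$, so this eigenform is ordinary.

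Modulo $\varpi$, the ordinary part of $S_w(U(6\mathfrak f)\cap U_0(p))$ depends only on $w$ modulo $p-1$ (Hida [H]). Hence there is an ordinary eigenform of weight $k$ and of this level belonging to $\mathfrak m$. It is unramified at each $v\mid p$, since a Steinberg component would have $U_v^2=\psi(v)Nv^{k-2}$, which is not a unit.

Thus $M\ne0$ for the weight $k$ and the level $\mathfrak n=6\mathfrak f$. Theorem 2 and (3.1.1) give $h^1(G_S,\chi^{-1})\ll L$. Since $\chi^{-1}=\theta^{-1}\omega$, the inequality (4.1.1) completes the proof. ∎
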